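\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{pb}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eu}{\mathbf{e}}
\newcommand{\La}{\Lambda}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
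\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Euler's rule and cluster integrable systems]{Euler's rule for threefold singularities\\ and cluster integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a completely integrable system from a non-commutative crepant resolution of a three-dimensional Gorenstein singularity.
The Hamiltonians count lattices in modules supported on curves, and they are compatible with mutations.
They generalize Euler's continuants and the dimer Hamiltonians of Goncharov and Kenyon, which correspond to toric singularities.
As an application, we prove complete integrability of the autonomous $Y$-system of any pair of bipartite affine $ADE$ diagrams.
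\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A frieze pattern of Coxeter~\cite{Cox} records the solutions of a linear difference equation with periodic coefficients.
This is the point of view of Morier-Genoud, Ovsienko and Tabachnikov~\cite{MOT}, who carried it over to the supercase.
One reason for the interest in such equations is that they explain the integrability of discrete dynamical systems related to cluster algebras.
The best known example is the pentagram map~\cite{OST,GSTV}, whose first integrals are coefficients of a monodromy.
For equations of second order, these coefficients are continuants, and Euler's rule lists their terms; see Ustinov's appendix to~\cite{MOT}.

Goncharov and Kenyon~\cite{GK} replaced Euler's rule by the enumeration of perfect matchings on a torus.
They obtained an integrable system for every convex lattice polygon, that is, for every \emph{toric} Gorenstein singularity of dimension three.
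Further examples come from loop groups~\cite{Wi1,FM} and from Hamiltonian reduction~\cite{BGMS}.
All these constructions start from a linear operator or from its spectral curve.

Some cluster systems appear to be integrable although no such operator is in sight.
Galashin and Pylyavskyy~\cite{GP} classified the analogs of the frieze rule built on two commuting affine Dynkin diagrams, and conjectured that the corresponding $Y$-systems are Arnold--Liouville integrable.
For two diagrams of type $\widehat A$, this is covered by~\cite{GK}.
For a pair such as $(\widehat E_8,\widehat E_8)$, to the best of our knowledge, not even candidates for the Hamiltonians were available.

Our aim is a form of Euler's rule that needs neither a linear operator nor a torus action.
The input is a non-commutative crepant resolution of a three-dimensional Gorenstein singularity, subject to the mild assumptions of Definition~\ref{NCCR}.
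Its quiver defines a Poisson torus.
To every curve through the singular point we attach a function on a hypersurface in this torus, by counting lattices in a module over $\C((z))$.

There are three main results.
Theorem~\ref{Main} states that these functions form a completely integrable system, with one Hamiltonian for each compact divisor of a crepant resolution.
In particular, every finite subgroup of $\SL_3(\C)$ defines an integrable system.
Theorem~\ref{Mut} states that the Hamiltonians are compatible with mutations.
Theorem~\ref{YThm} proves the conjecture of Galashin and Pylyavskyy, on the hypersurface where the dynamics is autonomous, for all pairs of graphs that come from finite subgroups of $\SL_2\times\SL_2$.
These include the tensor product of any two bipartite affine $ADE$ diagrams.
We do not claim that they exhaust the list of~\cite{GP}.
All variables in this paper are even.

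Several ideas are borrowed.
Euler characteristics of varieties of submodules entered cluster theory in~\cite{CC}, and our proof of Theorem~\ref{Mut} follows the mutation of $F$-polynomials in~\cite{DWZ}.
Williams~\cite{Wi2} wrote the Hamiltonians of the relativistic Toda lattice as cluster characters.
Perfect matchings are treated as modules over $\C[[z]]$ in~\cite{CKP}.
Counting lattices modulo translations is familiar from affine Springer fibers~\cite{KL}, and the stable lattice of Section~\ref{IndSec} is that of Langton~\cite{Lan}.
The role of the autonomous hypersurface is explained, in the toric case, in~\cite{BGM}.

Section~\ref{LatSec} defines the Hamiltonians, Section~\ref{IntSec} proves integrability, and Section~\ref{DynSec} treats the discrete dynamics.
Each of them opens with the classical case.
Section~\ref{OpenSec} lists open problems.
The known facts that we use are stated in the Appendix as (F1)--(F5).

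\section{Lattices and Hamiltonians}\label{LatSec}

In this section, we define the phase space and the functions that replace continuants.

\subsection{Classical Hill's equations and Euler's rule}\label{ClSec}

Consider the equation $f_i=a_if_{i-1}-f_{i-2}$ with $n$-periodic coefficients, and put $u_i=1/(a_ia_{i+1})$.
By Euler's rule, the trace of its monodromy equals $a_1\cdots a_n\sum_k(-1)^kh_k$, where
\begin{equation}\label{Euler}
h_k=\sum u_{i_1}\cdots u_{i_k}
\end{equation}
is the sum over the $k$-element subsets of $\Z/n$ that contain no two neighbors.
The polynomials $h_k$ commute with respect to the bracket $\{u_i,u_{i+1}\}=u_iu_{i+1}$.
They are the integrals of the Volterra lattice.
We will see in Section~\ref{CycSec} that the subsets in~\eqref{Euler} are lattices attached to the singularity $\C^3/\Z_n$.

\subsection{The quiver of a singularity and its phase space}

Let $R$ be the completed local ring of a point on a normal Gorenstein affine threefold over $\C$.
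Let $M=\bigoplus_{i\in I}M_i$ be a finite sum of reflexive $R$-modules, indecomposable and pairwise non-isomorphic.
Put $\delta_i=\rk M_i$ and $\delta=(\delta_i)\in\Z^I$.

\begin{defn}\label{NCCR}
The algebra $A=\End_R(M)$ is a \emph{non-commutative crepant resolution}~\cite{VdB} if it is a Cohen--Macaulay $R$-module and has finite global dimension.
We assume that the numbers $\delta_i$ have no common factor.
In Section~\ref{IntSec}, we also assume that $A$ and the $M_i$ are completions of data of the same kind on the affine threefold; this is automatic in graded examples.
\end{defn}

Examples include the algebras of consistent dimer models~\cite{Bro} and, for every finite group $G\subset\SL_3(\C)$, the algebra defined by the modules of covariants of the irreducible representations of $G$.

Let $S_i$ be the simple left $A$-modules.
The quiver of $A$ has $m_{ij}=\dim\Ext^1_A(S_i,S_j)$ arrows from $i$ to $j$; they are the irreducible maps $M_i\to M_j$.
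Put $b_{ij}=m_{ij}-m_{ji}$ and $B=(b_{ij})$.
We write $\chi(L,N)=\sum_a(-1)^a\dim\Ext^a_A(L,N)$.
By (F1), this form is skew-symmetric, and on dimension vectors it is given by
\begin{equation}\label{ChiB}
\chi(d,e)=-\sum_{i,j}b_{ij}d_ie_j.
\end{equation}
We extend it to $\Q^I$.
Lemma~\ref{Pair} will show that $B\delta=0$.

\begin{defn}
The \emph{phase space} is the hypersurface
$$
\X=\{y\in\R_{>0}^I\;:\;y^\delta=1\},
\qquad
y^d=\prod_i y_i^{d_i},
$$
with the Poisson bracket $\{y_i,y_j\}=b_{ij}\,y_iy_j$.
\end{defn}

The monomials $y^e$ with $Be=0$ are the Casimir functions.
Their level sets are the symplectic leaves, of dimension $\rk B$.

\subsection{Lattices along a curve}

By a \emph{curve} $C$ we mean an irreducible curve in $\Spec R$ that is not contained in the singular locus.
Let $\p$ be its ideal, $O\cong\C[[z]]$ the normalization of $R/\p$, and $F=\C((z))$.
The local ring $R_\p$ is regular of dimension two, so every reflexive module $N$ is free at $\p$.
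A \emph{lattice} in $N\otimes_RF$ is a finitely generated $R$-submodule that spans it over $F$.
It need not be stable under $O$.

\begin{defn}
An \emph{$M$-lattice along $C$} is a collection of lattices $\La_i\subset M_i\otimes_RF$ such that every homomorphism $M_i\to M_j$ sends $\La_i$ to $\La_j$.
Equivalently, $\La=\bigoplus\La_i$ is a finitely generated $A$-submodule of $V=M\otimes_RF$ that spans $V$.
\end{defn}

Multiplication by $z$ acts on $M$-lattices.

\begin{lem}\label{Finite}
Let $\La^0$ be an $O$-stable $M$-lattice.
There is an integer $c$ such that every $M$-lattice, after multiplication by a power of $z$, lies between $z^c\La^0$ and~$\La^0$.
\end{lem}

\begin{proof}
Since $M_\p$ is free, $A\otimes_RF=\End_F(V)$.
Therefore the image of $A$ in $\End_F(V)$ contains $z^c\End_O(\La^0)$ for some $c$.
Rescale $\La$ so that it is contained in $\La^0$ but not in $z\La^0$.
Then $\La\supset z^c\End_O(\La^0)\La=z^c\La^0$.
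\end{proof}

\subsection{The degree of a lattice}

Two lattices in the same space have a relative index
$$
[\La:\La']=\dim\La/(\La\cap\La')-\dim\La'/(\La\cap\La').
$$
We need an absolute version of it.
Consider the group of Weil divisors on $\Spec R$ with no component containing $C$.
Units of $R$ have order zero on $C$, so $\dv f\mapsto\ord_z(f|_C)$ is a well-defined homomorphism on the subgroup of principal divisors.
Fix an extension $\nu$ of this homomorphism to the whole group, with values in $\Q$.

Let $N$ be reflexive.
Choose $v_1,\ldots,v_r\in N$ forming a basis of $N_\p$, and put $N_0=\sum Rv_a$ and $\La_0=\sum Ov_a\subset N\otimes_RF$.
Let $\dv(N/N_0)$ be the divisor of the torsion module $N/N_0$.

\begin{defn}
The \emph{degree} of a lattice $\La\subset N\otimes_RF$ is the rational number
$$
\deg\La=[\La:\La_0]-\nu\bigl(\dv(N/N_0)\bigr).
$$
The degree of an $M$-lattice is the vector $(\deg\La_i)\in\Q^I$.
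\end{defn}

A change of basis by a matrix $g$ adds $\ord_z(\det g|_C)$ to both terms, so the degree does not depend on the basis.
If $\La'\subset\La$ are $M$-lattices, then $\deg\La-\deg\La'$ is the dimension vector of $\La/\La'$.
In particular, $\deg(z\La)=\deg\La-\delta$.

\begin{lem}\label{Add}
Let $N^\bullet$ be a bounded complex of reflexive modules, exact away from the closed point, and let $\La^\bullet\subset N^\bullet\otimes_RF$ be a subcomplex of lattices. Then
$$
\sum(-1)^a\deg\La^a=\sum(-1)^a\dim H^a(\La^\bullet).
$$
\end{lem}

\begin{proof}
The complex $N^\bullet_\p$ is split exact.
Choose bases so that the differential sends each basis vector to a basis vector or to zero.
After multiplication by a common element of $R\setminus\p$, they lie in $N^\bullet$.
Then $N_0^\bullet$ and $\La_0^\bullet$ are exact subcomplexes.
The complex $N^\bullet/N_0^\bullet$ is exact in codimension one, so the divisors cancel in the alternating sum.
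Comparing $\La^\bullet$ and $\La_0^\bullet$ with their intersection, we see that $\sum(-1)^a[\La^a:\La_0^a]$ is the Euler characteristic of $\La^\bullet$.
\end{proof}

\begin{lem}\label{Pair}
For every $M$-lattice $\La$ and every $A$-module $L$ of finite length, with dimension vector $[L]$, one has $\chi(L,\La)=\chi([L],\deg\La)$.
\end{lem}

\begin{proof}
Let $P_\bullet$ be a finite projective resolution of $L$.
The complex $\Hom_A(P_\bullet,M)$ consists of sums of the modules $M_i$, and its cohomology has finite length.
The alternating sum of the multiplicities of $M_i$ in it is $\chi(L,S_i)$.
Apply Lemma~\ref{Add} to the subcomplex of lattices $\Hom_A(P_\bullet,\La)$.
\end{proof}

Since $z\La\cong\La$, the lemma gives $B\delta=0$.

\subsection{Introducing the Hamiltonians}

Fix a vertex $o\in I$.
Let $\cL_C$ be the set of $M$-lattices with $0\le\deg\La_o<\delta_o$.
It is a fundamental domain for multiplication by $z$.
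By Lemma~\ref{Finite}, only finitely many degrees $d$ occur in $\cL_C$, and the lattices of degree $d$ form a closed subvariety $\cL_C(d)$ of a Grassmannian.
Let $\eu$ denote the topological Euler characteristic.

\begin{defn}\label{HamDef}
The \emph{Hamiltonian of the curve $C$} is the function on $\X$ given by
$$
H_C=\int_{\cL_C}y^{\deg\La}\,d\eu=\sum_d\eu\bigl(\cL_C(d)\bigr)\,y^d.
$$
\end{defn}

Thus $H_C$ is a Laurent polynomial with integer coefficients, multiplied by a monomial with rational exponents.
Since $y^\delta=1$, it does not depend on the fundamental domain.
Another choice of $\nu$ adds a fixed vector to all degrees.
This vector lies in $\ker B$ by Lemma~\ref{Pair}, so $H_C$ is multiplied by a Casimir function.
From now on, $\nu$ is fixed for each curve.

\subsection{Example: cyclic groups}\label{CycSec}

Let $\Z_n$ act on $\C^3$ with weights $(1,1,-2)$, and let $M_i$, $i\in\Z/n$, be the module of functions of weight $i$.
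The quiver has two arrows $i\to i+1$ and one arrow $i+2\to i$.
For $0<k<n/2$, let $C_k$ be the image of the arc $(z^{k/n},z^{k/n},z^{1-2k/n})$.
Here $R/\p=\C[[z]]$, so a lattice has the form $\La_i=z^{-d_i}O$, where $d_i=\deg\La_i\in-ki/n+\Z$.

Put $\varepsilon_i=d_{i+1}-d_i+k/n$.
These are integers with sum $k$.
The arrows impose the conditions
$$
\varepsilon_i\ge0,\qquad\varepsilon_i+\varepsilon_{i+1}\le1 .
$$
Hence the $M$-lattices modulo $z$ are the $k$-element subsets of $\Z/n$ without neighbors.
With the substitution $y_i=u_{i-1}/u_i$, we obtain
$$
H_{C_k}=(u_1\cdots u_n)^{-k/n}\,h_k,
$$
and the bracket on $\X$ comes from the Volterra bracket.
This is Euler's rule~\eqref{Euler}.

For a dimer model and a toric arc, the integers $\varepsilon$ are attached to the edges, and their sum at each vertex is $1$.
They define a perfect matching, and this is how the Hamiltonians of~\cite{GK} appear.

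\section{Complete integrability}\label{IntSec}

In this section, we prove that the functions $H_C$ commute and that there are enough of them.

\subsection{The toric case and the general statement}

In the system of Goncharov and Kenyon, the Hamiltonians are indexed by the interior lattice points of a polygon.
These points correspond to the compact divisors of a crepant resolution of the toric singularity.
In this form, the statement holds in general.

Let $X\to\Spec R$ be the crepant resolution given by (F3).
Let $E_1,\ldots,E_s$ be the two-dimensional components of its fiber over the closed point.

\begin{thm}\label{Main}
Let $A$ be a non-commutative crepant resolution as in Definition~\ref{NCCR}.

(i) The symplectic leaves of $\X$ have dimension $2s$.

(ii) For any two curves $C$ and $C'$, one has $\{H_C,H_{C'}\}=0$.

(iii) There are curves $C_1,\ldots,C_s$ such that the functions $H_{C_1},\ldots,H_{C_s}$, together with a basis of Casimir monomials, have linearly independent differentials on a dense open subset of $\X$.

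Therefore, $H_{C_1},\ldots,H_{C_s}$ form a completely integrable system on $\X$.
\end{thm}

\subsection{Compact divisors and the rank of the bracket}

The equivalence $\Phi$ of (F3) preserves $\chi$.
It identifies $K=\Q^I$ with the rational Grothendieck group of sheaves on $X$ supported on the closed fiber.
Let $K_1\subset K$ be spanned by the sheaves with support of dimension at most one.
The classes of the sheaves $\cO_{E_j}$ form a basis of $K/K_1$.

\begin{lem}\label{Lag}
The subspace $K_1$ is equal to its orthogonal complement with respect to $\chi$, and $\rk B=2s$.
\end{lem}

\begin{proof}
The space $K_1$ is spanned by the structure sheaves of points and of irreducible complete curves.
Each of these is orthogonal to itself by skew-symmetry, and two distinct ones are orthogonal by (F4a).
Hence $K_1\subset K_1^\perp$.

For a complete curve $Z$, one has $\chi(\cO_{E_j},\cO_Z)=-E_j\cdot Z$.
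Suppose that a class congruent to $\sum c_j[\cO_{E_j}]$ modulo $K_1$ lies in $K_1^\perp$.
Then $\sum c_jE_j$ has degree zero on all complete curves, and all $c_j$ vanish by (F4b).
Hence $K_1^\perp=K_1$.

In particular, $\ker B\subset K_1$, and $K_1/\ker B$ is a Lagrangian subspace of codimension $s$ in $K/\ker B$.
\end{proof}

This proves Part (i) of the theorem.

Let $\widetilde C\subset X$ be the strict transform of a curve $C$.
It is finite over $C$, so that $\La_C=\Phi(\cO_{\widetilde C})$ is a finitely generated $A$-module.
This module is torsion-free over $R/\p$, and $\La_C\otimes F$ is a module over $\End_F(V)$ of the same dimension as $V$.
It is therefore isomorphic to $V$, and we regard $\La_C$ as an $M$-lattice along $C$.

\begin{lem}\label{Link}
Let $\La$ and $\La'$ be $M$-lattices along distinct curves $C$ and $C'$. Then
$$
-\chi(\deg\La,\deg\La')=\dim\Ext^1_A(\La,\La')-\dim\Ext^1_A(\La',\La).
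$$
\end{lem}

\begin{proof}
There are no nonzero homomorphisms between $\La$ and $\La'$ in either direction.
By (F1), the right-hand side is $-\chi(\La,\La')$.
By Lemma~\ref{Pair} and skew-symmetry, the difference $\chi(\La,\La')-\chi(\deg\La,\deg\La')$ does not change when $\La$ or $\La'$ is replaced by a sublattice.
Any two lattices along a curve have a common sublattice, so we may take $\La=\La_C$ and $\La'=\La_{C'}$.

Then $\chi(\La,\La')=\chi(\cO_{\widetilde C},\cO_{\widetilde C'})=0$ by (F4a).
Furthermore, for $\xi\in K_1$, Lemma~\ref{Pair} and (F4a) give $\chi(\xi,\deg\La_C)=\chi(\xi,\cO_{\widetilde C})=0$.
By Lemma~\ref{Lag}, $\deg\La_C\in K_1$, and likewise $\deg\La_{C'}\in K_1$.
Hence $\chi(\deg\La_C,\deg\La_{C'})=0$.
\end{proof}

\subsection{Commutativity}

Let $C\ne C'$; primes will mark the objects attached to $C'$.
For $d\in\Q^I$, let $\cP_d$ be the variety of pairs $(\La,\La')$ such that $\La\in\cL_C$, and $\La'$ is an $M$-lattice along $C'$ of degree $d-\deg\La$.
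Consider the two constructible functions
$$
\alpha=\dim\Ext^1_A(\La,\La'),\qquad\beta=\dim\Ext^1_A(\La',\La)
$$
on $\cP_d$.
Formula~\eqref{ChiB} and Lemma~\ref{Link} give
\begin{equation}\label{Bracket}
\{H_C,H_{C'}\}=\sum_{d\bmod\Z\delta}y^d\int_{\cP_d}(\alpha-\beta)\,d\eu.
\end{equation}
Part (ii) of the theorem is thus a consequence of the following statement.

\begin{prop}\label{Count}
For every $d$, one has $\int_{\cP_d}(\alpha-\beta)\,d\eu=0$.
\end{prop}

\begin{proof}
We count the lattices in $V\oplus V'$ in two ways.
Choose $r\in\p\setminus\p'$ and $r'\in\p'\setminus\p$.
Let $N\subset V\oplus V'$ be a finitely generated $A$-submodule such that $N\cap V$ and $N\cap V'$ are $M$-lattices.
Denote by $\pr N$ and $\pr'N$ its projections to $V$ and $V'$.
We have
\begin{equation}\label{Squeeze}
r'\pr N\subset N\cap V\subset\pr N,
\qquad
r\pr'N\subset N\cap V'\subset\pr'N.
\end{equation}
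The quotients $\pr N/(N\cap V)$ and $\pr'N/(N\cap V')$ are isomorphic.
Therefore
$$
\deg\pr N+\deg(N\cap V')=\deg(N\cap V)+\deg\pr'N.
$$
Consider only those $N$ for which this vector is $d$, and define two sets of them:
$$
\cD_1=\{N:\ \pr N\in\cL_C\},\qquad\cD_2=\{N:\ N\cap V\in\cL_C\}.
$$
By Lemma~\ref{Finite} and~\eqref{Squeeze}, both are constructible subsets of a Grassmannian.

The automorphism $\tau=(z,z'^{-1})$ of $V\oplus V'$ preserves $d$.
It lowers both $\deg\pr N$ and $\deg(N\cap V)$ by $\delta$, so that $\cD_1$ and $\cD_2$ are two fundamental domains for $\tau$.
By~\eqref{Squeeze}, the difference of these two degrees is bounded.
Hence $\cD_1$ can be cut into finitely many constructible pieces, which powers of $\tau$ carry isomorphically onto the pieces of a decomposition of $\cD_2$.
The virtual Poincar\'e polynomials of $\cD_1$ and $\cD_2$ are therefore equal; see (F5).

Next, consider the map
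$$
\cD_1\to\cP_d,\qquad N\mapsto(\pr N,\,N\cap V').
$$
The submodules $N$ over a point $(\La,\La')$ are the graphs of the homomorphisms $\La\to V'/\La'$.
The element $r$ kills $\La$ and is invertible on $V'$, so $\Ext^*_A(\La,V')=0$.
It follows that the fiber is
$$
\Hom_A(\La,V'/\La')\cong\Ext^1_A(\La,\La').
$$
These homomorphisms are the $A$-linear maps $\La/r'\La\to r^{-1}\La'/\La'$.
They are the solutions of a finite linear system depending algebraically on $(\La,\La')$.
After a stratification of $\cP_d$, the set $\cD_1$ is thus a union of vector bundles, of rank $\alpha$.
In the same way, the map $N\mapsto(N\cap V,\pr'N)$ presents $\cD_2$ as a union of vector bundles of rank $\beta$ over strata of $\cP_d$.

Let $\cP_d^{a,b}$ be the locus where $\alpha=a$ and $\beta=b$.
We have proved that
$$
\sum_{a,b}P(\cP_d^{a,b};t)\,\bigl(t^{2a}-t^{2b}\bigr)=0.
$$
Divide by $t^2-1$ and put $t=1$.
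\end{proof}

\subsection{Independence}\label{IndSec}

For each $j$, choose a smooth point $p_j\in E_j$ that lies on no other component of the exceptional locus.
Choose a smooth germ of a curve $\widetilde C_j\subset X$ through $p_j$, transversal to $E_j$, and let $C_j$ be its image in $\Spec R$.
The generic point of $\widetilde C_j$ is not exceptional.
Hence $C_j$ is a curve in our sense, and $\widetilde C_j=\Spec O$ is its strict transform.
Let $\theta$ be the stability parameter that defines $X$.

\begin{lem}\label{Lead}
The Hamiltonian $H_{C_j}$ is the sum of the monomial $y^{d_j}$, where $d_j=\deg\La_{C_j}$, and of terms in $y^d$ with $\theta(d)>\theta(d_j)$.
\end{lem}

\begin{proof}
The lattice $\La=\La_{C_j}$ is $O$-stable, and $W=\La/z\La=\Phi(\cO_{p_j})$ is a $\theta$-stable module.
Let $\La'$ be another $M$-lattice.
Since $\theta(\delta)=0$, we may rescale it and assume that $\La'\subset\La$.
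Filter $\La/\La'$ by the images of the modules $z^a\La$.
Each graded piece is a quotient of $W$.
Therefore
$$
\theta(\deg\La')-\theta(\deg\La)=-\theta([\La/\La'])\ge0,
$$
with equality only if every piece is $0$ or $W$.

In the case of equality, $\La/\La'=\Phi(\mathcal Q)$ for a sheaf $\mathcal Q$ supported at $p_j$.
The projection $\La\to\La/\La'$ comes from a morphism $\cO_{\widetilde C_j}\to\mathcal Q$, whose kernel is $z^a\cO_{\widetilde C_j}$ for some $a$.
The functor $\Phi$ is exact on sheaves with affine support, so $\La'=z^a\La$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}, Part (iii)]
By Lemma~\ref{Pair},
$$
\chi([\cO_{E_k}],d_j)=\chi(\cO_{E_k},\cO_{\widetilde C_j})=-E_k\cdot\widetilde C_j.
$$
This is $-1$ for $k=j$ and $0$ otherwise.
Hence $d_1,\ldots,d_s$ are linearly independent modulo $\ker B$.

Consider the functions $H_{C_j}$ and the monomials $y^e$, where $e$ runs over a basis of $\ker B/\Q\delta$.
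By Lemma~\ref{Lead}, each of them has a unique term of least $\theta$-weight.
The exponents of these terms are linearly independent modulo $\delta$.
Distinct products of our functions thus have distinct leading terms, so that the functions are algebraically independent.
They are Laurent polynomials in suitable roots of the $y_i$, and the independence of the differentials follows.
\end{proof}

\subsection{Finite subgroups of $\SL_3$}

Let $G\subset\SL_3(\C)$ be finite, and let $A$ be the algebra of its modules of covariants.
The quiver of $A$ is the McKay quiver, and $\delta$ lists the dimensions of the irreducible representations.
The eigenvalues of $B$ are the numbers $\tr g^{-1}-\tr g=\det(1-g)$, one for each conjugacy class.

\begin{cor}
The McKay quiver of every finite subgroup $G\subset\SL_3(\C)$ carries a completely integrable system.
The number of its Hamiltonians is half the number of conjugacy classes of $G$ that do not have the eigenvalue $1$.
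\end{cor}

For abelian $G$, the quiver is that of a dimer model on the hexagonal lattice.
For non-abelian $G$, Definition~\ref{HamDef} involves lattices of higher rank.

\section{Mutations and discrete dynamics}\label{DynSec}

We now show that the Hamiltonians are first integrals of cluster transformations.

\subsection{Friezes and classical $Y$-systems}

Let $\Gamma$ and $\Delta$ be the adjacency matrices of two graphs on the same vertex set $I=I_0\sqcup I_1$.
Assume that both graphs are bipartite for this decomposition, and that $\Gamma\Delta=\Delta\Gamma$.
The \emph{$Y$-system} is the recurrence
\begin{equation}\label{YSys}
Y_i(t+1)\,Y_i(t-1)=\frac{\prod_j\bigl(1+Y_j(t)\bigr)^{\Gamma_{ij}}}{\prod_j\bigl(1+Y_j(t)^{-1}\bigr)^{\Delta_{ij}}},
\end{equation}
where $Y_i(t)$ is defined for $i\in I_{t\bmod2}$.
When the graphs have no common edge, it is a sequence of cluster mutations~\cite{FZ}.
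It preserves the Poisson bracket
\begin{equation}\label{YBr}
\{Y_i(0),Y_j(-1)\}=(\Delta-\Gamma)_{ij}\,Y_i(0)\,Y_j(-1),
\end{equation}
for which variables with the same $t$ commute.
This is a standard consequence of the relation $\Gamma\Delta=\Delta\Gamma$.

If $\Gamma$ is a path and $\Delta=0$, then~\eqref{YSys} is satisfied by the products of the top and bottom entries of the diamonds in a Coxeter frieze, and it is periodic.
Periodicity holds for the tensor product of any two Dynkin diagrams~\cite{Kel}.
The pentagram map is a system of this form on a torus~\cite{Gli}.

\subsection{Invariance under mutations}

Let $k$ be a vertex without loops, that is, $m_{kk}=0$.
Consider the complex
$$
M_k\to M^{\out}\to M^{\inn}\xrightarrow{\ \pi\ }M_k
$$
of (F2), and put $M_k'=\ker\pi$.
The \emph{mutation} $M'$ of $M$ is obtained by replacing $M_k$ with $M'_k$.
It defines a non-commutative crepant resolution again~\cite{IW}.
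Define
\begin{equation}\label{YMut}
y_k'=y_k^{-1},\qquad y_i'=y_i\,y_k^{m_{ik}}(1+y_k)^{m_{ki}-m_{ik}}\quad(i\ne k).
\end{equation}
If no $2$-cycle passes through $k$, this is the usual mutation of $y$-variables.
Since $\rk M^{\inn}=\rk M^{\out}=\delta_k+\delta'_k$, we have $y'^{\,\delta'}=y^\delta$.
Thus~\eqref{YMut} identifies the two phase spaces.

\begin{thm}\label{Mut}
Let $H_C$ and $H'_C$ be the Hamiltonians of a curve $C$, computed from $M$ and from $M'$.
Then $H'_C(y')=H_C(y)$.
\end{thm}

Put $\overline M=\bigoplus_{i\ne k}M_i$.
We need three properties of $M_k$, all contained in (F2):
\begin{enumerate}
\item[(a)] every map $\overline M\to M_k$ factors through $M^{\inn}$;
\item[(b)] every map $M_k\to\overline M$ factors through $M^{\out}$;
\item[(c)] every endomorphism of $M_k$ is a scalar plus a map that factors through a sum of copies of $\overline M$.
\end{enumerate}

\begin{lem}\label{Sym}
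The module $M'_k$ has the same properties, with $M^{\inn}$ and $M^{\out}$ interchanged.
\end{lem}

\begin{proof}
Property (a) follows from the exactness of the complex obtained by applying $\Hom_R(\overline M,-)$.

Let $g\colon M'_k\to\overline M$.
Applying $\Hom_R(-,\overline M)$ also gives an exact complex, so the composition $M^{\out}\to M'_k\to\overline M$ factors through a map $h\colon M^{\inn}\to\overline M$.
The maps $g$ and $h$ agree on the image of $M^{\out}$, which has full rank in $M'_k$.
Hence $g$ is the restriction of $h$, and this proves (b).

By (b), an endomorphism $u$ of $M'_k$ extends to an endomorphism $\tilde u$ of $M^{\inn}$.
The latter induces an endomorphism of the image of $\pi$, and hence of its double dual $M_k$.
By (F2), this endomorphism has the form $c+\pi\sigma$, with $c\in\C$.
Then $\tilde u-c-\sigma\pi$ maps $M^{\inn}$ to $M'_k$, and its restriction to $M'_k$ is $u-c$.
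This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Mut}]
Choose $o\ne k$, and fix an $\overline M$-lattice $\overline\La$ of degree $\bar d$.
It defines lattices $\La^{\inn}$ and $\La^{\out}$, of degrees
$$
d_{\inn}=\sum_i m_{ik}\bar d_i,\qquad d_{\out}=\sum_j m_{kj}\bar d_j.
$$
In $M_k\otimes F$, let $\La_{\min}$ be the image of $\La^{\inn}$, and let $\La_{\max}$ be the preimage of $\La^{\out}$.
Then $\La_{\min}\subset\La_{\max}$; denote their degrees by $a$ and $b$.
By (a), (b) and (c), the extensions of $\overline\La$ to an $M$-lattice are given by \emph{all} the vector subspaces between $\La_{\min}$ and $\La_{\max}$.
The Euler characteristic of a Grassmannian is a binomial coefficient.
Hence $\overline\La$ contributes
$$
y^{\bar d}\,y_k^{a}(1+y_k)^{b-a}
$$
to $H_C$.
By Lemma~\ref{Sym}, it contributes $y'^{\,\bar d}\,(y'_k)^{a'}(1+y'_k)^{b'-a'}$ to $H'_C$.
Here $a'$ and $b'$ are the degrees of the image $\La'_{\min}$ of $\La^{\out}$ and of the preimage $\La'_{\max}$ of $\La^{\inn}$ in $M'_k\otimes F$.

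Lemma~\ref{Add} applies to the exact sequences
$$
0\to\La'_{\max}\to\La^{\inn}\to\La_{\min}\to0,\qquad
0\to\La_{\max}\to\La^{\out}\to\La'_{\min}\to0,
$$
and gives $a+b'=d_{\inn}$ and $a'+b=d_{\out}$.
By~\eqref{YMut}, the second contribution equals
$$
y^{\bar d}\,y_k^{d_{\inn}-b'}(1+y_k)^{d_{\out}-d_{\inn}+b'-a'}=y^{\bar d}\,y_k^{a}(1+y_k)^{b-a}.
$$
It remains to integrate over $\overline\La$ with respect to the Euler characteristic.
\end{proof}

\begin{cor}\label{Loop}
Suppose that a sequence of mutations takes the modules $M_i$ to the modules $(M_i\otimes J)^{**}$, where $J$ is reflexive of rank one.
Then the resulting transformation of $\X$ preserves every Hamiltonian $H_C$.
\end{cor}

\begin{proof}
The two collections have the same endomorphism algebra.
An element $v\in J$ that generates $J_\p$ identifies their lattices.
This identification adds $-\nu(\dv(J/Rv))\,\delta$ to all degrees, so the two Hamiltonians are given by the same formula on $\X$.
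Now apply Theorem~\ref{Mut}.
\end{proof}

\subsection{Pairs of affine Dynkin diagrams}

Let $G\subset\SL(U_1)\times\SL(U_2)$ be a finite group, where $U_1=U_2=\C^2$, and assume that $G$ contains $\iota=(-1,-1)$.
Let $I$ be the set of irreducible representations of $G$.
It splits into $I_0$ and $I_1$ according to the sign by which $\iota$ acts.
Define $\Gamma$ and $\Delta$ by
$$
U_1\otimes\rho=\bigoplus_\sigma\Gamma_{\rho\sigma}\,\sigma,\qquad
U_2\otimes\rho=\bigoplus_\sigma\Delta_{\rho\sigma}\,\sigma.
$$
These matrices commute, and by the McKay correspondence their connected components are affine $ADE$ diagrams.
The groups $G=G_1\times G_2$ with $-1\in G_1$ and $-1\in G_2$ give the tensor products of all pairs of bipartite affine $ADE$ diagrams.

The $Y$-system~\eqref{YSys} has the conserved quantity
$$
q=\prod_{\rho\in I_0}Y_\rho(0)^{\dim\rho}\Big/\prod_{\rho\in I_1}Y_\rho(-1)^{\dim\rho}.
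$$
Let $\X$ be the space of positive initial data $(Y(-1),Y(0))$ with $q=1$, equipped with the bracket~\eqref{YBr}.
Let $\phi\colon\X\to\X$ be the shift $t\mapsto t+2$.

We first realize $\phi$ by mutations of modules.
Grade the ring $S=\mathrm{Sym}(U_1\oplus U_2)$ by placing $U_1$ in degree $1$ and $U_2$ in degree $-1$.
Then $S_0$ is the coordinate ring of the quadric cone of dimension three.
Put $R=S_0^G$, and
$$
M_{\rho,t}=(\rho\otimes S_t)^G\quad(\rho\in I_{t\bmod2}),\qquad
M^{(t)}=\bigoplus_\rho M_{\rho,t}\oplus\bigoplus_\sigma M_{\sigma,t+1}.
$$
We complete these at the vertex of the cone, keeping the notation.

\begin{lem}\label{Cone}
Each $M^{(t)}$ defines a non-commutative crepant resolution of $R$.
There are $\Gamma_{\rho\sigma}$ arrows from $M_{\rho,t}$ to $M_{\sigma,t+1}$, there are $\Delta_{\rho\sigma}$ arrows in the opposite direction, and there are no other arrows.
Mutating successively at all the summands $M_{\rho,t}$ gives $M^{(t+1)}$.
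Moreover, $M_{\rho,t+2}\cong(M_{\rho,t}\otimes J)^{**}$, where $J=S_2^G$.
\end{lem}

\begin{proof}
The group generated by $G$ and the grading torus acts on $\C^4$ by matrices of determinant one.
Outside a subset of codimension two, it acts freely and with closed orbits.
By the standard properties of such actions~\cite{SV}, the ring $R$ is normal and Gorenstein, the module $M_{\rho,t}$ is reflexive of rank $\dim\rho$, the last assertion of the lemma holds, and
$$
\Hom_R(M_{\rho',t'},M_{\rho,t})=\Hom_G(\rho',\rho\otimes S_{t-t'}).
$$
In particular, the modules $M_{\rho,t}$ are indecomposable and pairwise non-isomorphic, and one summand of $M^{(t)}$ has rank one.
The $S_0$-modules $S_{-1},S_0,S_1$ are Cohen--Macaulay, and therefore so is $\End_R(M^{(t)})$.

Consider the two Koszul complexes
$$
0\to S_{m-1}\to U_1\otimes S_m\to S_{m+1},\qquad
0\to S_{m+1}\to U_2\otimes S_m\to S_{m-1}.
$$
Both are exact.
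For $m\in\{-1,0,1\}$, their last maps are surjective, except that the first complex has cokernel $\C$ for $m=-1$, and the second has cokernel $\C$ for $m=1$.
Splice them at $S_{m+1}$, take $m=t+1$, tensor with $\rho$ and pass to invariants.
We obtain a complex
\begin{equation}\label{Kos}
M_{\rho,t}\to\bigoplus_\sigma M_{\sigma,t+1}^{\Gamma_{\rho\sigma}}\to\bigoplus_\sigma M_{\sigma,t+1}^{\Delta_{\rho\sigma}}\to M_{\rho,t},
\end{equation}
in which the kernel of the last map is $M_{\rho,t+2}$.

Apply $\Hom_R(M_{\rho',t'},-)$ to~\eqref{Kos}, with $t'\in\{t,t+1,t+2\}$.
By the above, the result is exact unless $(\rho',t')$ is $(\rho,t)$ or $(\rho,t+2)$.
For $(\rho',t')=(\rho,t)$, the only cohomology is $\C$ at the right end.
Thus~\eqref{Kos} gives the minimal projective resolution of the simple right module at the vertex $(\rho,t)$.
This holds for $M^{(t)}$, and it remains true after some other summands $M_{\rho',t}$ are replaced by $M_{\rho',t+2}$.
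Exchanging $U_1$ and $U_2$ gives the resolutions at the vertices $(\sigma,t+1)$ of $M^{(t)}$.
Hence the global dimension is three, the complex~\eqref{Kos} is that of (F2), and the statements on arrows and mutations follow.
\end{proof}

\begin{thm}\label{YThm}
Let $2s$ be the number of conjugacy classes $g=(g_1,g_2)$ of $G$ with $\tr g_1\ne\tr g_2$.
The symplectic leaves of $\X$ have dimension $2s$, and each of them is preserved by $\phi^{|G|}$.
The map $\phi$ has $s$ Poisson commuting first integrals, independent of each other and of the Casimir functions.
Thus the $Y$-system~\eqref{YSys} is completely integrable on the hypersurface $q=1$.
\end{thm}

\begin{proof}
On the phase space of $M^{(t)}$, put $y_{\rho,t}=Y_\rho(t)$ and $y_{\sigma,t+1}=Y_\sigma(t-1)^{-1}$.
By Lemma~\ref{Cone}, the phase space of $M^{(0)}$ is then $\X$ with the bracket~\eqref{YBr}.
The formulas~\eqref{YMut}, applied at all the vertices $(\rho,t)$, become the recurrence~\eqref{YSys}.
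Two such steps take $M^{(0)}$ to $(M^{(0)}\otimes J)^{**}$.
By Corollary~\ref{Loop}, the map $\phi$ preserves the Hamiltonians of Theorem~\ref{Main}.
The rank of the bracket is that of $\Gamma-\Delta$, whose eigenvalues are the numbers $\tr g_1-\tr g_2$.

It remains to consider the Casimir functions.
Their logarithms are linear combinations of the functions
$$
\ell_g(t)=\sum_{\rho\in I_{t\bmod2}}\tr\rho(g)\,\log Y_\rho(t),\qquad t=-1,0,
$$
where $\tr g_1=\tr g_2$.
For such $g$, equation~\eqref{YSys} gives
$$
\ell_g(t+1)+\ell_g(t-1)=\tr(g_1)\,\ell_g(t).
$$
If $g_1\ne\pm1$, its eigenvalues are distinct roots of unity, and $\ell_g$ has period $|G|$.
Otherwise, $g$ is $1$ or $\iota$.
We have $\ell_\iota(t)=(-1)^t\ell_1(t)$ and $\ell_1(t)-\ell_1(t-1)=\log q=0$.
\end{proof}

\begin{rem}
The condition $q=1$ cannot be omitted.
For $q\ne1$, the Casimir function $\ell_1(t)$ is a non-constant arithmetic progression, and no iterate of $\phi$ preserves a symplectic leaf.
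This is the non-autonomous regime of the $q$-Painlev\'e equations; see~\cite{BGM}.
\end{rem}

\begin{ex}
For the pair $(\widehat A_1,\widehat A_1)$, there are $4$ variables and one Hamiltonian.
For $(\widehat D_4,\widehat D_4)$, the group is the square of the quaternion group; there are $25$ variables, and the leaves have dimension $14$.
For $(\widehat E_8,\widehat E_8)$, there are $81$ variables, and the space $\X$ carries $8$ Casimir functions and $36$ commuting Hamiltonians.
\end{ex}

\section{Open problems}\label{OpenSec}

\subsection{The Hamiltonians}

Theorem~\ref{Main} gives independence on a generic symplectic leaf.
It says nothing about the signs of the coefficients.

\begin{pb}
Are the coefficients of the functions $H_{C_j}$ non-negative?
Are these functions independent on every leaf of $\X$, and are their common level sets on a leaf compact?
\end{pb}

In the toric case, a generic complex level set is an open subset of the Jacobian of a spectral curve.

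\begin{pb}
Describe the complex level sets for a non-abelian subgroup of $\SL_3(\C)$, and for the pair $(\widehat E_8,\widehat E_8)$.
\end{pb}

\subsection{Other systems}

The classification of~\cite{GP} consists of $40$ infinite families and $13$ exceptional quivers.

\begin{pb}
Which of them do not come from subgroups of $\SL_2\times\SL_2$?
Can these be treated with projective representations?
\end{pb}

Euler's rule has a supersymmetric version, found by Ustinov in the appendix to~\cite{MOT}.

\begin{pb}
Extend Definition~\ref{HamDef} to odd variables, in such a way that the cyclic groups of Section~\ref{CycSec} give supercontinuants.
\end{pb}

\section*{Appendix: Elements of non-commutative resolutions}

We collect here the known facts used above.
The notation is that of Definition~\ref{NCCR}.

\medskip
\noindent
{\bf (F1) Duality.}
Let $L$ and $N$ be finitely generated $A$-modules whose supports meet only at the closed point.
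Then the spaces $\Ext^a_A(L,N)$ are finite-dimensional, and
$$
\Ext^a_A(L,N)\cong\Ext^{3-a}_A(N,L)^*.
$$
Indeed, the trace identifies the Cohen--Macaulay bimodule $A$ with $\Hom_R(A,R)$.
The complexes $R\Hom_A(L,N)$ and $R\Hom_A(N,L)$ are therefore dual over $R$, and local duality applies; see~\cite[Section 3]{IR}.

\medskip
\noindent
{\bf (F2) The exchange complex.}
By (F1), the minimal projective resolution of $S_k$ is obtained by applying $\Hom_R(-,M)$ to a complex
$$
M_k\to M^{\out}\to M^{\inn}\to M_k,\qquad
M^{\out}=\bigoplus_jM_j^{m_{kj}},\quad M^{\inn}=\bigoplus_iM_i^{m_{ik}},
$$
extended by zero on both sides.
This complex is exact away from the closed point.
Applying $\Hom_R(M,-)$ to it gives the minimal resolution of the simple right module at $k$.
In particular, for $i\ne k$, both $\Hom_R(M_i,-)$ and $\Hom_R(-,M_i)$ make it exact.
Also, every endomorphism of $M_k$ is a scalar plus a map that factors through $M^{\inn}\to M_k$.
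See~\cite{IR,IW}.

\medskip
\noindent
{\bf (F3) The commutative resolution.}
Choose a linear form $\theta$ on $\Q^I$ such that $\theta(\delta)=0$, and $\theta(e)\ne0$ for every integer vector $e\ne0,\delta$ with $0\le e_i\le\delta_i$.
A module of dimension vector $\delta$ is \emph{stable} if $\theta<0$ on all its proper nonzero quotients.
Let $X$ be the main component of the moduli space of stable modules, and let $\mathcal V$ be the universal bundle.
Then $X\to\Spec R$ is a projective crepant resolution, and
$$
\Phi(\mathcal F)=R\Gamma(X,\mathcal V\otimes\mathcal F)
$$
is an $R$-linear equivalence between the bounded derived categories of coherent sheaves on $X$ and of finitely generated $A$-modules.
This is~\cite[Theorem 6.3.1]{VdB} in dimension three, after base change to the completion.
For finite groups, it is due to Bridgeland, King and Reid~\cite{BKR}.
The functor $\Phi$ sends the structure sheaf of a closed point to the corresponding stable module.

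\medskip
\noindent
{\bf (F4) Intersections on $X$.}
(a) If two coherent sheaves have supports of dimension at most one that meet in a finite set of closed points, then their Euler form is zero.
This follows from Serre's vanishing theorem~\cite[Chapter V]{Ser}, since $1+1<3$.

(b) If a divisor $\sum c_jE_j$ has degree zero on every complete curve in the closed fiber, then it is zero.
This follows from the negativity lemma~\cite[Lemma 3.39]{KM}.

\medskip
\noindent
{\bf (F5) Euler characteristics.}
A complex constructible set $Z$ has a virtual Poincar\'e polynomial $P(Z;t)$, with $P(Z;1)=\eu(Z)$.
It is additive under constructible decompositions and invariant under bijective morphisms.
The total space of a vector bundle of rank $a$ over $Z$ has the polynomial $t^{2a}P(Z;t)$.
The integral of a constructible function $f$ is $\int f\,d\eu=\sum_c c\,\eu(f^{-1}(c))$, and it satisfies the Fubini theorem.

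\begin{thebibliography}{99}

\bibitem{BGM}
M.~Bershtein, P.~Gavrylenko, A.~Marshakov,
{\it Cluster integrable systems, $q$-Painlev\'e equations and their quantization},
J. High Energy Phys. 2018, no.~2, 077.

\bibitem{BGMS}
M.~Bershtein, P.~Gavrylenko, A.~Marshakov, M.~Semenyakin,
{\it Cluster reductions, mutations, and $q$-Painlev\'e equations}, preprint, 2024.

\bibitem{BKR}
T.~Bridgeland, A.~King, M.~Reid,
{\it The McKay correspondence as an equivalence of derived categories},
J. Amer. Math. Soc. {\bf 14} (2001).

\bibitem{Bro}
N.~Broomhead,
{\it Dimer models and Calabi--Yau algebras},
Mem. Amer. Math. Soc. {\bf 215} (2012).

\bibitem{CC}
P.~Caldero, F.~Chapoton,
{\it Cluster algebras as Hall algebras of quiver representations},
Comment. Math. Helv. {\bf 81} (2006).

\bibitem{CKP}
\.I.~\c{C}anak\c{c}\i, A.~King, M.~Pressland,
{\it Perfect matching modules, dimer partition functions and cluster characters},
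Adv. Math. {\bf 443} (2024).

\bibitem{Cox}
H.~S.~M.~Coxeter,
{\it Frieze patterns}, Acta Arith. {\bf 18} (1971).

\bibitem{DWZ}
H.~Derksen, J.~Weyman, A.~Zelevinsky,
{\it Quivers with potentials and their representations II: applications to cluster algebras},
J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem{FM}
V.~Fock, A.~Marshakov,
{\it Loop groups, clusters, dimers and integrable systems},
in: Geometry and Quantization of Moduli Spaces, Birkh\"auser, 2016.

\bibitem{FZ}
S.~Fomin, A.~Zelevinsky,
{\it Cluster algebras IV: coefficients}, Compos. Math. {\bf 143} (2007).

\bibitem{GP}
P.~Galashin, P.~Pylyavskyy,
{\it Quivers with additive labelings: classification and algebraic entropy},
arXiv:1704.05024.

\bibitem{GSTV}
M.~Gekhtman, M.~Shapiro, S.~Tabachnikov, A.~Vainshtein,
{\it Integrable cluster dynamics of directed networks and pentagram maps},
Adv. Math. {\bf 300} (2016).

\bibitem{Gli}
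M.~Glick,
{\it The pentagram map and $Y$-patterns}, Adv. Math. {\bf 227} (2011).

\bibitem{GK}
A.~Goncharov, R.~Kenyon,
{\it Dimers and cluster integrable systems},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013).

\bibitem{IR}
O.~Iyama, I.~Reiten,
{\it Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras},
Amer. J. Math. {\bf 130} (2008).

\bibitem{IW}
O.~Iyama, M.~Wemyss,
{\it Maximal modifications and Auslander--Reiten duality for non-isolated singularities},
Invent. Math. {\bf 197} (2014).

\bibitem{KL}
D.~Kazhdan, G.~Lusztig,
{\it Fixed point varieties on affine flag manifolds},
Israel J. Math. {\bf 62} (1988).

\bibitem{Kel}
B.~Keller,
{\it The periodicity conjecture for pairs of Dynkin diagrams},
Ann. of Math. {\bf 177} (2013).

\bibitem{KM}
J.~Koll\'ar, S.~Mori,
{\it Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{Lan}
S.~Langton,
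{\it Valuative criteria for families of vector bundles on algebraic varieties},
Ann. of Math. {\bf 101} (1975).

\bibitem{MOT}
S.~Morier-Genoud, V.~Ovsienko, S.~Tabachnikov,
{\it Introducing supersymmetric frieze patterns and linear difference operators},
with an appendix by A.~Ustinov, arXiv:1501.07476.

\bibitem{OST}
V.~Ovsienko, R.~Schwartz, S.~Tabachnikov,
{\it The pentagram map: a discrete integrable system},
Comm. Math. Phys. {\bf 299} (2010).

\bibitem{Ser}
J.-P.~Serre,
{\it Local algebra}, Springer, 2000.

\bibitem{SV}
\v{S}.~\v{S}penko, M.~Van den Bergh,
{\it Non-commutative resolutions of quotient singularities for reductive groups},
Invent. Math. {\bf 210} (2017).

\bibitem{VdB}
M.~Van den Bergh,
{\it Non-commutative crepant resolutions},
in: The Legacy of Niels Henrik Abel, Springer, 2004.

\bibitem{Wi1}
H.~Williams,
{\it Double Bruhat cells in Kac--Moody groups and integrable systems},
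Lett. Math. Phys. {\bf 103} (2013).

\bibitem{Wi2}
H.~Williams,
{\it Toda systems, cluster characters, and spectral networks},
Comm. Math. Phys. {\bf 348} (2016).

\end{thebibliography}

\end{document}
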